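\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thr}{Theorem}[section]
\newtheorem{lem}[thr]{Lemma}
\newtheorem{prop}[thr]{Proposition}
\newtheorem{cor}[thr]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thr]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\DeclareMathOperator{\STD}{STD}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\wt}{wt}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\Pin}{P^{\mathrm{in}}}
\newcommand{\Pout}{P^{\mathrm{out}}}

\begin{document}

\title{Edge weights of $W\!$-graphs for Specht modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The \(W\!\)-graph ideals of Howlett and Nguyen give a recursive construction
of the Kazhdan--Lusztig \(W\!\)-graph of a Specht module. We prove that every
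positive integer occurs as an edge weight of such a graph, even when the
number of rows is bounded by an absolute constant, and that computing the
weight of a single edge is \(\#\mathrm P\)-hard. In particular the
Kazhdan--Lusztig coefficients \(\mu(x,y)\) of the symmetric groups are
unbounded, and computing Kazhdan--Lusztig polynomials of permutations is
\(\#\mathrm P\)-hard. We also show that the largest value of \(\mu\) on the
symmetric group of degree \(n\) grows at least exponentially with \(n\).
\end{abstract}

\maketitle

\section{Introduction}

Let \(W_n\) be the symmetric group of degree \(n\), regarded as a Coxeter
group of type \(A_{n-1}\). For each partition \(\lambda\) of \(n\), the Specht
module \(S^\lambda\) of the Hecke algebra is afforded by a \(W\!\)-graph
\(\Gamma_\lambda\) on the standard \(\lambda\)-tableaux. This is the graph of
a left cell, and its edge weights are the coefficients \(\mu(x,y)\) of Kazhdan
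and Lusztig \cite{KL}. Howlett and Nguyen \cite{HN} proposed a recursion for
\(\Gamma_\lambda\) that never leaves the set of standard tableaux, and Nguyen
\cite{N} proved it correct. He later characterized these graphs by
combinatorial axioms \cite{N2}. Both results concern the whole graph, which
usually has at least exponentially many vertices. One would like to know how
large the weights can be, and whether a given weight can be found directly
from the two tableaux.

For shapes with two rows there is a direct rule, due to Lascoux and
Sch\"utzenberger \cite{LS}, and all weights are \(0\) or \(1\). The
\emph{0--1 conjecture} asserted that \(\mu\) takes only these values on every
\(W_n\). McLarnan and Warrington \cite{MW} disproved it by finding the value
\(4\) in \(W_{10}\) and the value \(5\) inside a left cell of \(W_{16}\).
Further values were found by computer \cite{War}; see also the numerical study
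\cite{LTV}. Polo \cite{Polo} showed that every polynomial in \(\N[t]\) with
constant term \(1\) is a Kazhdan--Lusztig polynomial of some \(W_n\), but his
theorem does not prescribe the difference of the lengths and so does not
control \(\mu\). Scott and Xi \cite{SX} obtained arbitrarily large values of
\(\mu\) in affine type \(A\). To our knowledge it has remained open whether
\(\mu\) is bounded on the finite symmetric groups, and no hardness result has
been known for their Kazhdan--Lusztig polynomials.

In this paper we answer both questions. We show that there is a constant
\(m_0\) such that every positive integer is an edge weight of
\(\Gamma_\lambda\) for some \(\lambda\) with at most \(m_0\) rows
(Theorem~\ref{allintegers}). We show that computing the weight of the edge
joining two given tableaux is \(\#\mathrm P\)-hard (Theorem~\ref{hard}). Thus
no rule for the edges of \(\Gamma_\lambda\) can be evaluated in time
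polynomial in \(n\), unless permanents can be computed in polynomial time. We
also show that the set of values of \(\mu\) is closed under multiplication,
which gives exponential growth (Theorem~\ref{product}).

The first two results come from a link with cluster algebras. Expand a
Chevalley generator of the quantum coordinate ring of the unitriangular group
as a Laurent polynomial in an arbitrary quantum seed. We prove that every
integer occurring as a coefficient in this expansion is an edge weight of some
\(\Gamma_\lambda\) (Theorem~\ref{bridge}). The deep input is the theorem of
Kang, Kashiwara, Kim and Oh \cite{KKKO} and of Qin \cite{Qin} that cluster
monomials belong to the dual canonical basis. The idea of reading Laurent
coefficients as structure constants is taken from Hernandez and Leclerc
\cite{HL}. To obtain suitable seeds we remove crossings from a drawing of a
quiver by mutation, an idea we learnt from Fomin, Igusa and Lee \cite{FIL}.
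Here we must also keep the degrees of all cluster variables polynomially
bounded.

The paper is arranged as follows. Section~\ref{sec:words} recalls the
description of Kazhdan--Lusztig polynomials by canonical bases. In
Section~\ref{sec:gen} we turn matrix coefficients of Chevalley generators into
edge weights, and deduce the product theorem. Section~\ref{sec:cluster}
establishes the link with cluster algebras, and Section~\ref{sec:lattice}
constructs the seeds. The main theorems are proved in
Section~\ref{sec:specht}.

\section{\(W\!\)-graphs, words and canonical bases}\label{sec:words}

We follow the notation of \cite{N}. For \(x<y\) in \(W_n\), let
\(\mu(x,y)=\mu(y,x)\) be the coefficient of \(t^{(l(y)-l(x)-1)/2}\) in
\(P_{x,y}(t)\), and put \(\mu(x,y)=0\) for all other pairs. Let
\(\tau(x)=\{\,s\in S\mid sx<x\,\}\). By \cite{KL},
\begin{equation}\label{sym}
\mu(x,y)=\mu(x^{-1},y^{-1})=\mu(w_0x,w_0y),
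\end{equation}
where \(w_0\) is the longest element. Two permutations lie in the same left
cell if and only if they have the same Robinson--Schensted recording tableau.
The insertion tableau identifies a left cell of shape \(\lambda\) with the set
\(\STD(\lambda)\) of standard tableaux. The resulting \(W\!\)-graph
\(\Gamma_\lambda=(\STD(\lambda),\mu,\tau)\) does not depend on the cell
\cite{KL,Ar}. By \cite[Section~6]{N} it is the graph constructed from the
\(W\!\)-graph ideal of standard tableaux.

\begin{defn}
A pair \((t,u)\) of standard \(\lambda\)-tableaux is \emph{relevant} if
\(\tau(t)\nsubseteq\tau(u)\). An \emph{edge weight} of \(\Gamma_\lambda\) is a
nonzero number \(\mu(t,u)\) with \((t,u)\) relevant.
\end{defn}

Thus we count only those weights that actually occur in the matrices of the
generators \(T_s\).

Let \(U\) be the quantized enveloping algebra of \(\mathfrak{sl}_m\), with the
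conventions of \cite{Lu}. Its parameter is \(v\); we put \(q=v^{-1}\) and
\([d]=(q^d-q^{-d})/(q-q^{-1})\) for \(d\in\Z\). Let \(V\) be the natural
module. The standard basis of \(V^{\otimes n}\) consists of the words of
length \(n\) in the letters \(1,\dots,m\), and two such words have the same
weight if and only if they have the same content. The generator \(F_i\) acts
on a word as the sum over all ways of changing one letter \(i\) into \(i+1\).
The coefficient is \(q^r\), where \(r\) is the number of letters \(i\) minus
the number of letters \(i+1\) to the right of the changed letter. Similarly
\(E_i\) changes one \(i+1\) into \(i\), with coefficient \(q^{-r}\), where now
\(r\) is counted to the left.

The module \(V^{\otimes n}\) has a bar involution commuting with all \(E_i\)
and \(F_i\). It has a canonical basis of bar-invariant elements
\[
c_y=\sum_x p_{x,y}\,x,\qquad p_{y,y}=1,\qquad p_{x,y}\in q\Z[q]\ \text{ for }x\ne y .
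\]
A bar-invariant \(\Z[q]\)-combination of words is determined by its reduction
modulo \(q\). We write \(\mu[x,y]\) for the coefficient of \(q\) in
\(p_{x,y}\), and we define matrix coefficients by
\[
E_ic_y=\sum_xE_i(x,y)c_x,\qquad F_ic_y=\sum_xF_i(x,y)c_x .
\]
These coefficients are bar-invariant and lie in \(q^{1-n}\Z[q]\). Hence each
is an integer combination of \([1],\dots,[n]\).

The standardization \(\st(x)\in W_n\) of a word \(x\) is obtained by numbering
its letters in increasing order, equal letters being numbered from left to
right. We need the following known facts.

\begin{prop}\label{known}
\begin{itemize}
\item[(i)] \cite{FKK,Br} If \(x\) and \(y\) have the same content, and
\(\hat x=w_0\st(x)\) and \(\hat y=w_0\st(y)\), then
\(p_{x,y}=q^{l(\hat y)-l(\hat x)}P_{\hat x,\hat y}(q^{-2})\).
\item[(ii)] \cite[4.1.2, 27.3]{Lu} For words \(y\) and \(y'\),
\[
c_{yy'}=c_y\otimes c_{y'}+\sum_{\wt x<\wt y}\pi_{x,x'}\,c_x\otimes c_{x'},
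\qquad \pi_{x,x'}\in q\Z[q].
\]
Moreover
\[
\overline{c_y\otimes c_{y'}}=c_y\otimes c_{y'}
+(q-q^{-1})\sum_iF_ic_y\otimes E_ic_{y'}+\cdots,
\]
where in the omitted terms the weight of the first factor is lowered by a sum
of at least two simple roots.
\end{itemize}
\end{prop}

Suppose that \(x\) and \(y\) have the same content and that \(x\) is
lexicographically greater than \(y\). Then \(\hat x\) is lexicographically
smaller than \(\hat y\), so \(\hat y\not<\hat x\) in the Bruhat order. By (i)
and \eqref{sym},
\begin{equation}\label{dict}
\mu[x,y]=\mu(\st(x),\st(y)).
\end{equation}
In particular every nonzero \(\mu[x,y]\) is a value of \(\mu\) on \(W_n\).
Conversely, by (i), every nonzero value of \(\mu\) on \(W_n\) has the form
\(\mu[x,y]\), where \(x\) and \(y\) are rearrangements of \(12\cdots n\).

\section{Edge weights and Chevalley generators}\label{sec:gen}

Our starting point is a formula for \(\mu\) on concatenated words. We write
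\(\alpha_i\) for the simple roots.

\begin{lem}\label{concat}
\begin{itemize}
\item[(i)] If \(x\) and \(y\) have the same content, then
\(p_{zxz',zyz'}=p_{x,y}\) for all words \(z\) and \(z'\).
\item[(ii)] Let \(x\) and \(y\) be words of equal length with
\(\wt x=\wt y-\alpha_i\), and let \(x'\) and \(y'\) be words of equal length
with \(\wt x'=\wt y'+\alpha_i\). Then \(\mu[xx',yy']\) is the coefficient of
\(q\) in
\[
(q-q^{-1})\,F_i(x,y)\,E_i(x',y').
\]
\end{itemize}
\end{lem}

\begin{proof}
In the expansion of Proposition~\ref{known}(ii), the leading term is the only
one whose first factor has weight \(\wt y\). Applying this to the products
\(z\cdot y\) and \(zy\cdot z'\) gives (i).

For (ii), the same expansion gives
\(p_{xx',yy'}=\sum_{z,z'}\pi_{z,z'}\,p_{x,z}\,p_{x',z'}\), which is congruent
to \(\pi_{x,x'}\) modulo \(q^2\). Comparing the coefficients of
\(c_x\otimes c_{x'}\) in \(c_{yy'}\) and in \(\overline{c_{yy'}}\) gives
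\[
\pi_{x,x'}-\overline{\pi_{x,x'}}=(q-q^{-1})F_i(x,y)E_i(x',y').
\]
Since \(\pi_{x,x'}\in q\Z[q]\), the result follows.
\end{proof}

Next we move an arbitrary pair of words into a single left cell.

\begin{lem}\label{cell}
Let \(x\) and \(y\) be words of length \(n\) in \(1,\dots,m\) with the same
content, whose first letters satisfy \(x_1>y_1\). Then there is a relevant
pair \((t,u)\) of standard tableaux with at most \(m\) rows such that
\(\mu(t,u)=\mu[x,y]\). It can be found in time polynomial in \(m\) and \(n\).
\end{lem}

\begin{proof}
Let \(z=(m-1)^{n+1}(m-2)^{2(n+1)}\cdots1^{(m-1)(n+1)}\), and consider the
words \(x^+=x_1xz\) and \(y^+=x_1yz\). By Lemma~\ref{concat}(i) and
\eqref{dict}, we have \(\mu[x,y]=\mu(\st(x^+),\st(y^+))\).

For every \(j\), each suffix of \(x^+\) or \(y^+\) contains at least as many
letters \(j\) as letters \(j+1\). The insertion tableau of a word with this
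property has only the letter \(j\) in row \(j\). As \(x^+\) and \(y^+\) have
the same content, they have the same insertion tableau, and it has at most
\(m\) rows. Insertion commutes with standardization, so \(\st(x^+)^{-1}\) and
\(\st(y^+)^{-1}\) lie in the same left cell. Let \(u\) and \(t\) be their
respective insertion tableaux. Then \(\mu(t,u)=\mu[x,y]\) by \eqref{sym}.
Finally, \(y^+\) begins with a strict decrease and \(x^+\) does not, whence
\(s_1\in\tau(t)\setminus\tau(u)\).
\end{proof}

\begin{prop}\label{extract}
Let \(x\) and \(y\) be words of length \(n\) in \(1,\dots,m\) with
\(\wt x=\wt y+\alpha_i\), and write \(E_i(x,y)=\sum_{d=1}^ne_d[d]\). For each
\(d\) we have \(e_d=\mu(t,u)\) for a relevant pair of tableaux with at most
\(m\) rows, which can be found in time polynomial in \(m\) and \(n\).
\end{prop}

\begin{proof}
Put \(y_0=i(i+1)^{d-1}\) and \(x_0=(i+1)^d\). The word \(i^d\) is the only one
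of its weight, so it is bar-invariant. Hence \(F_i^{(d-1)}(i^d)\) is
bar-invariant, and it is congruent to \(y_0\) modulo \(q\). It therefore
equals \(c_{y_0}\), and so \(F_i(x_0,y_0)=[d]\). By Lemma~\ref{concat}(ii),
\(\mu[x_0x,y_0y]\) is the coefficient of \(q\) in
\((q^d-q^{-d})\sum_je_j[j]\). For \(j\ge1\), the coefficient of \(q\) in
\((q^d-q^{-d})[j]\) is \(1\) if \(j=d\) and \(0\) otherwise. Thus
\(\mu[x_0x,y_0y]=e_d\), and Lemma~\ref{cell} applies.
\end{proof}

These elementary facts already show that \(\mu\) is unbounded.

\begin{thr}\label{product}
If \(a\) is a value of \(\mu\) on \(W_n\) and \(a'\) is a value of \(\mu\) on
\(W_{n'}\), then \(aa'\) is a value of \(\mu\) on \(W_{n+n'+2}\). In
particular \(4^k\) is a value of \(\mu\) on \(W_{12k-2}\) for every \(k\ge1\).
\end{thr}

\begin{proof}
We may assume that \(aa'\ne0\), and we take \(m\) as large as necessary. Write
\(a=\mu[x,y]\), where \(x\) and \(y\) are rearrangements of \(12\cdots n\).
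By Lemma~\ref{concat}(i) we may move their longest common prefix to the end of
both words. Then \(x_1\ne y_1\), and \(x_1>y_1\) by
Proposition~\ref{known}(ii). After an order-preserving relabelling, we may
prefix to both words a new letter lying between \(y_1\) and \(x_1\). Now
replace the two permutations by their inverses. We obtain rearrangements \(x\)
and \(y\) of \(12\cdots(n+1)\) with \(\mu[x,y]=a\), such that \(1\) precedes
\(2\) in \(x\) and \(2\) precedes \(1\) in \(y\).

For a rearrangement \(z\), let \(z^F\) be obtained by changing \(1\) into
\(2\), and \(z^E\) by changing \(2\) into \(1\). Then \(F_1z=q^{-1}z^F\) and
\(E_1z=q^{-1}z^E\) if \(1\) precedes \(2\) in \(z\), while \(F_1z=z^F\) and
\(E_1z=z^E\) otherwise. Hence \(F_1c_y\) is a bar-invariant
\(\Z[q]\)-combination of words, and reduction modulo \(q\) shows that
\[
F_1c_y=c_{y^F}+\sum_z\mu[z,y]\,c_{z^F},
\]
summed over those \(z\) in which \(1\) precedes \(2\). We have \(x^F\ne y^F\),
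for otherwise \(\hat x>\hat y\) and \(p_{x,y}=0\). So \(F_1(x^F,y)=a\). In the
same way \(a'\) gives words \(x'\) and \(y'\) of length \(n'+1\) with
\(E_1(x'^E,y')=a'\). Lemma~\ref{concat}(ii) now gives
\(\mu[x^Fx'^E,yy']=aa'\). The last assertion follows because \(4\) is a value
of \(\mu\) on \(W_{10}\), by \cite{MW}.
\end{proof}

\section{Edge weights and quantum cluster algebras}\label{sec:cluster}

Let \(\ff\) be Lusztig's algebra of type \(A_{m-1}\), with generators
\(\theta_i\) and canonical basis \(\BB\). Write \(|b|\) for the weight of
\(b\); the \emph{degree} of a homogeneous element is the height of its weight.
Let \(\BB^*=\{\,b^*\mid b\in\BB\,\}\) be the basis of \(\ff\) dual to \(\BB\)
under the form of \cite[1.2.3]{Lu}, and define \(\kappa_i(b,b')\) by
\[
\theta_i^*\,b^*=\sum_{b'\in\BB}\kappa_i(b,b')\,b'^* .
\]
Equivalently, \(\kappa_i(b,b')\) is the coefficient of \(b\) in
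\({}_ir(b')\), in the notation of \cite[1.2.13]{Lu}. It lies in
\(\N[v,v^{-1}]\), by \cite[14.4.13]{Lu}.

Let \(\nu=\sum_j\nu_j\omega_j\) be a dominant weight and \(\eta_\nu\) a highest
weight vector of the simple module \(V_\nu\). Let \(x_\nu\) be the weakly
decreasing word of weight \(\nu\) that does not contain the letter \(m\).
Suppose that \(b\in\BB\) has degree at most \(\min_j\nu_j\). Then
\(b^-\eta_\nu\) is nonzero and belongs to the canonical basis of \(V_\nu\).
Using Kashiwara operators, write \(b=\tilde f_{i_1}\cdots\tilde f_{i_h}1\),
and put \(x_\nu(b)=\tilde f_{i_1}\cdots\tilde f_{i_h}x_\nu\); on words these
operators act by the usual bracketing rule. By \cite[27.1.7, 27.1.8]{Lu}, the
elements \(c_x\), for \(x\) in the crystal component of \(x_\nu\), give the
canonical basis of a subquotient of \(V^{\otimes n}\) isomorphic to \(V_\nu\).
Hence \(E_i(x_\nu(b),x_\nu(b'))\) is the coefficient of \(b^-\eta_\nu\) in
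\(E_ib'^-\eta_\nu\).

\begin{lem}\label{Eformula}
Let \(b,b'\in\BB\) with \(|b'|=|b|+\alpha_i\), and write
\(\kappa_i(b,b')=\sum_k\kappa_kv^k\). If every \(\nu_j\) is at least the
degree of \(b'\), then
\[
E_i(x_\nu(b),x_\nu(b'))=\sum_k\kappa_k\,[A+k],
\qquad\text{where } A=\nu_i-\langle\alpha_i^\vee,|b|\rangle .
\]
\end{lem}

\begin{proof}
By \cite[3.1.6]{Lu},
\[
(v-v^{-1})E_ib'^-\eta_\nu=K_i\,{}_ir(b')^-\eta_\nu-r_i(b')^-K_i^{-1}\eta_\nu .
\]
Put \(\kappa=\kappa_i(b,b')\). Since \(b\) and \(b'\) are bar-invariant,
\cite[1.2.14]{Lu} shows that the coefficient of \(b\) in \(r_i(b')\) is
\(v^{\langle\alpha_i^\vee,|b|\rangle}\overline\kappa\). So the coefficient of
\(b^-\eta_\nu\) on the right is \(v^A\kappa-v^{-A}\overline\kappa\).
\end{proof}

We now recall the cluster structure on \(\ff\), attached to the reduced word
\((1,2,1,3,2,1,\dots)\) for the longest element of \(W_m\). Put
\[
e_1=(1,0),\qquad e_2=(-1,1),\qquad e_3=(0,-1).
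\]
The \emph{initial quiver} has as vertices the points \((a,b)\in\Z^2\) with
\(a,b\ge1\) and \(a+b\le m\). Those with \(a+b=m\) are frozen. There is an
arrow \(p\to p+e_i\) whenever both points are vertices and one of them is not
frozen. We call \((1,1)\) the \emph{corner}. At \(v=1\), the variable at
\((a,b)\) is the minor of a generic unitriangular matrix on rows \(1,\dots,a\)
and columns \(b+1,\dots,b+a\); its degree is \(ab\).

\begin{thr}\label{clusterfacts}
Adjoin \(v^{1/2}\) to the scalars.
\begin{itemize}
\item[(i)] \cite{BFZ,GLS} The algebra \(\ff\) is a quantum cluster algebra
with the initial quiver just described. Its cluster variables are homogeneous
of positive degree. The variable at the corner is \(\theta_1^*\), up to a
power of \(v^{1/2}\).
\item[(ii)] \cite{KKKO,Qin} Every quantum cluster monomial belongs to
\(\BB^*\), up to a power of \(v^{1/2}\). Here frozen variables may occur with
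arbitrary nonnegative exponents.
\item[(iii)] \cite{Ki,GLS} At \(v=1\), each \(b^*\) is a polynomial in the dual
root vectors. Its lexicographically leading monomial has coefficient \(1\),
and the exponent of this monomial is the Lusztig datum of \(b\). The datum of
the \(k\)-th initial variable is the indicator vector of those positions
\(j\le k\) of the reduced word that carry the same letter as position \(k\).
\end{itemize}
\end{thr}

Conventions in the literature differ by powers of \(v^{1/2}\), by replacing
\(v\) with \(v^{-1}\), and by reversing all arrows or all products. None of
these changes affects what follows.

We also use some general facts from \cite{BZ}. In each seed there are
normalized Laurent monomials \(X^g\), and \(X^gX^{g'}\) is a power of
\(v^{1/2}\) times \(X^{g+g'}\). Every cluster variable is a finite combination
of the \(X^g\), and setting \(v^{1/2}=1\) gives its classical Laurent
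expansion. The columns of the exchange matrix are linearly independent.
Finally, the variable \(X_k\) removed by a mutation at \(k\) has the form
\begin{equation}\label{qexchange}
X_k=Y_1+Y_2,\qquad Y_2Y_1=v^eY_1Y_2\quad\text{with } e\ne0,
\end{equation}
where \(Y_1\) and \(Y_2\) are monomials of the new seed in which the new
variable has exponent \(-1\).

Let \(f\) denote the initial variable at the corner. In any seed, write
\begin{equation}\label{laurent}
f=\sum_g\gamma_gX^g,\qquad \gamma_g\in\Z[v^{1/2},v^{-1/2}].
\end{equation}
By an \emph{oracle} we shall mean one that returns \(\mu(t,u)\) for a relevant
pair of standard tableaux.

\begin{thr}\label{bridge}
Consider the expansion \eqref{laurent} in any seed, and suppose that
\(\gamma_g\ne0\).
\begin{itemize}
\item[(i)] The coefficients of \(\gamma_g\) are nonnegative. Each nonzero one
is an edge weight of \(\Gamma_\lambda\) for some \(\lambda\) with at most
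\(m\) rows.
\item[(ii)] Suppose that we are given \(g\), a sequence of mutations leading
to the seed, and a number \(K\). Suppose that \(K\) bounds \(m\), the length
of the sequence, the degrees of all cluster variables met along it, and the
absolute values of all exponents in \eqref{laurent}. Then \(\gamma_g(1)\) can
be computed with an oracle in time polynomial in \(K\).
\end{itemize}
\end{thr}

\begin{proof}
Let \(a=(K,\dots,K)\), where \(K\) bounds the absolute values of the exponents
in \eqref{laurent}. Then \(fX^a\) is the sum of the terms
\(\gamma_{g'}X^{a+g'}\), each multiplied by a power of \(v^{1/2}\), and all the
\(X^{a+g'}\) are cluster monomials. By Theorem~\ref{clusterfacts}(ii), \(X^a\)
and \(X^{a+g}\) correspond to elements \(b\) and \(b'\) of \(\BB\), and
\(\kappa_1(b,b')\) is \(\gamma_g\) times a power of \(v^{1/2}\). This proves
nonnegativity. In Lemma~\ref{Eformula}, take \(\nu\) so large that
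\(A+k\ge1\) whenever \(\kappa_k\ne0\). Then \(\kappa_k\) is the coefficient of
\([A+k]\) in \(E_1(x_\nu(b),x_\nu(b'))\), and Proposition~\ref{extract}
completes the proof of (i).

For (ii), we first compute Lusztig data. By Theorem~\ref{clusterfacts}(iii),
the datum of a cluster monomial is the sum of the data of its factors. In an
exchange relation, the data of the old and new variables add up to the larger
of the data of the two monomials on the right. So we can follow the sequence
of mutations and find the data of \(b\) and \(b'\). Their degrees are bounded
by a polynomial \(h\) in \(K\).

Each Kashiwara operator is computed on Lusztig data by \(O(m^3)\) of the
piecewise linear moves of \cite{Lu90}; see \cite{GL} for the comparison of the
two bases. Hence, for \(\nu=h\sum_j\omega_j\), we can write down the words
\(x_\nu(b)\) and \(x_\nu(b')\) in polynomial time. By
Proposition~\ref{extract}, polynomially many calls to the oracle determine
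\(E_1(x_\nu(b),x_\nu(b'))\). Its value at \(v=1\) is \(\sum_k\kappa_k(A+k)\).
Repeat the computation with \(\nu+\omega_1\) in place of \(\nu\), which
increases \(A\) by \(1\). The difference of the two values is
\(\sum_k\kappa_k=\gamma_g(1)\).
\end{proof}

\section{Quivers in the triangular lattice}\label{sec:lattice}

In this section \(v=1\). For a seed with variables \(x_j\), let \(b_{jk}\) be
the number of arrows \(j\to k\) minus the number of arrows \(k\to j\). The
exchange relation at \(k\) is
\[
x_kx_k'=\Pin_k+\Pout_k,\qquad
\Pin_k=\prod_{j\to k}x_j,\qquad \Pout_k=\prod_{k\to j}x_j .
\]
The two monomials have the same degree, which we denote by \(h_k\). It bounds
the degrees of \(x_k\) and \(x_k'\), and also every \(|b_{jk}|\).

\begin{lem}\label{degree}
Mutation at \(k\) does not change \(h_k\). For each other mutable vertex \(j\),
it replaces \(h_j\) by a number that is at most \(h_j+|b_{jk}|h_k\).
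\end{lem}

\begin{proof}
The first statement is clear, and so is the second if \(b_{jk}=0\). If
\(b_{kj}>0\), then the only new arrows leaving \(j\) go to \(k\). So the new
\(\Pout_j\) divides \(\Pout_j(x_k')^{b_{kj}}\). If \(b_{jk}>0\), use
\(\Pin_j\) instead.
\end{proof}

We shall keep track of a set of mutable vertices, called \emph{active}, and
mutate only at these. To \emph{discard} a vertex is to remove it from this
set; its variable stays in the seed. The \emph{active quiver} is the full
subquiver on the active vertices. Its behaviour under mutation does not depend
on the other vertices. We write \(H\) for the largest \(h_k\) with \(k\)
active.

\begin{lem}\label{contract}
Suppose that the active quiver is acyclic and has \(N\) vertices. Let \(Y\) be
a set of active vertices, each having exactly one incoming arrow and at most
two outgoing arrows in the active quiver. Mutate at the vertices of \(Y\) one
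at a time, in an order compatible with the arrows, discarding each after its
mutation. Then the arrows of the new active quiver correspond to the directed
paths of the old one whose ends lie outside \(Y\) and whose interior vertices
lie in \(Y\). Throughout the process, \(H\) is at most \(3N^2\) times its
initial value. The same holds with all directions reversed.
\end{lem}

\begin{proof}
Mutating at \(k\) and discarding it replaces each path \(j\to k\to l\) by an
arrow \(j\to l\). No arrows cancel, since the quiver is acyclic. This gives
the first claim. Let \(H_0\) be the initial value of \(H\). Before
\(k\in Y\) is mutated, \(h_k\) can change only at the mutation of its original
predecessor. By Lemma~\ref{degree} and induction, \(h_k\le NH_0\). At the time
of its mutation, \(k\) is joined to any active vertex by at most two arrows.
Hence \(h_j\le H_0+2N^2H_0\) for \(j\notin Y\).
\end{proof}

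\begin{defn}
A \emph{three-layer quiver} is a connected quiver with vertex set
\(\{0\}\sqcup\mathcal U\sqcup\mathcal C\), with one arrow from \(0\) to each
\(u\in\mathcal U\), and in which every other arrow goes from \(\mathcal U\) to
\(\mathcal C\). Multiple arrows from \(\mathcal U\) to \(\mathcal C\) are
allowed.
\end{defn}

\begin{prop}\label{realize}
Let \(Q\) be a three-layer quiver with \(s\ge2\) arrows. In time polynomial in
\(s\), one can find an integer \(m\), a set of active vertices of the initial
quiver, and a sequence of mutations and discards with the following
properties. The corner is never mutated. The final active quiver is \(Q\),
with the corner as the vertex \(0\). The integer \(m\), and \(H\) at every
stage, are bounded by a polynomial in \(s\).
\end{prop}

\begin{proof}
\emph{Step 1: a model of valence three.}
Let \(D=\lceil\log_2s\rceil+1\). For each vertex \(z\) of \(Q\) that has
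outgoing arrows, take a tree rooted at \(z\) and directed away from \(z\). We
require that \(z\) has one child, that every other vertex has at most two
children, and that the leaves lie at distance \(D\) from \(z\) and are labelled
by the arrows leaving \(z\). For the arrows entering \(z\), take a similar
tree directed towards \(z\). Identify the two leaves that carry the same
label. The result is a quiver \(G\) in which every vertex has valence at most
\(3\), and the vertex \(0\) has valence \(1\).

Subdivide each arrow of \(G\) into a directed path of seven arrows, and add a
path \(o\to o'\to0\) with two new vertices. Call the result \(G'\). It has a
level function \(\ell\), which increases by \(1\) along each arrow and
satisfies \(\ell(o)=0\) and \(0\le\ell\le28D+2\). Let \(G''\) be the same graph
with every edge directed from even level to odd level. Every vertex of \(G''\)
is a source or a sink.

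\emph{Step 2: a drawing.}
A \emph{line} will mean a line through a point of \(\Z^2\) in one of the
directions \(e_1,e_2,e_3\). It is specified by the constant value of \(b\),
\(-a-b\) or \(a\) on it, respectively. Two lines of different directions meet
in a point of \(\Z^2\). Three lines of different directions are concurrent if
and only if their values sum to zero. We claim that \(G''\) can be drawn in
the quadrant \(a,b\ge0\), with \(o\) at the origin and with polynomially
bounded integer coordinates, so that the following hold.
\begin{itemize}
\item[(a)] Each arrow is a segment which runs from tail to head in one of the
directions \(e_i\).
\item[(b)] Distinct segments lie on distinct lines.
\item[(c)] A point lying on more than one segment is either a vertex of
\(G''\) incident with all of them, or an interior point of exactly two.
\end{itemize}

To prove this, assign distinct directions to the edges of \(G\) at each vertex,
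using \(e_1\) at the vertex \(0\). Consider an edge of \(G\) that has been
assigned \(e_i\) at its end of even level and \(e_j\) at its end of odd level.
Choose \(d_1,\dots,d_7\in\{1,2,3\}\) with \(d_1=i\) and \(d_7=j\), with
consecutive terms distinct, and with \(\{d_1,d_3,d_5\}=\{1,2,3\}\). Every
element of \(\Z^2\) is a combination of \(e_1,e_2,e_3\) with positive integer
coefficients. Hence there are positive integers \(\lambda_k\), of bounded
size, with \(\sum_k(-1)^{k-1}\lambda_ke_{d_k}=0\). They define a closed
polygon with seven sides, starting and ending at the origin. We magnify it by
a factor \(R\) and use it as a model for the edge.

We shall choose three lines through each vertex of \(G\) and five further
lines for each edge. Let \(L\) be the total number of lines, and put
\(\rho=4(L+L^2)\). We require that the lines be distinct, and that no three be
concurrent except for the three through a vertex of \(G\). When the lines are
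chosen in turn, this excludes at most \(L+L^2\) values for each new line. So
we can first place the vertices of \(G\), one at a time, at points with
coordinates in \([0,\rho]\). For each edge we then choose five lines whose
values are within \(\rho\) of those of the five middle sides of its model.
Together with the lines of the assigned directions through the two ends, they
determine a path of seven segments. Its corners lie within \(O(\rho)\) of
those of the model. If \(R\) is a sufficiently large constant multiple of
\(\rho\), each segment therefore points the same way as in the model, and (a)
holds for it.

Translate the drawing into the open quadrant. Draw a segment from the vertex
\(0\) in the direction \(e_3\) down to the axis \(b=0\), and place \(o'\) at
its end. Join the origin \(o\) to \(o'\) in the direction \(e_1\). Our choice
of lines gives (b) and (c), and the claim is proved.

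\emph{Step 3: removing the crossings.}
Magnify the drawing by \(4\), and translate it by \((1,1)\), so that \(o\)
becomes the corner. Choose \(m\) so that all lattice points on the segments
are mutable vertices, and declare these to be active. Both \(m\) and \(H\) are
polynomially bounded, since initially \(H\le3m^2\).

Consecutive points of a segment are joined by an arrow in its direction.
Because of the magnification, any other arrow between active vertices joins
two neighbours of a point \(p\) at which two segments meet. For \(i\ne j\)
there is an arrow \(p+e_i\to p-e_j\), because \(e_1+e_2+e_3=0\). There is no
arrow between \(p+e_i\) and \(p+e_j\), or between \(p-e_i\) and \(p-e_j\). So
there are no extra arrows near a vertex of \(G''\), which is a source or a
sink. At a crossing \(p\) of segments with directions \(e_i\) and \(e_j\), the
extra arrows are exactly
\[
p+e_i\to p-e_j\qquad\text{and}\qquad p+e_j\to p-e_i .
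\]
Mutation at \(p\) creates an arrow from each of \(p-e_i,\,p-e_j\) to each of
\(p+e_i,\,p+e_j\). Two of these four cancel the extra arrows. The other two
are \(p-e_i\to p+e_i\) and \(p-e_j\to p+e_j\).

Mutate at every crossing and discard it. The neighbourhoods of different
crossings are disjoint, so \(H\) is at most doubled. The active quiver is now
\(G''\) with each arrow subdivided into a directed path. Applying
Lemma~\ref{contract} to the interior vertices of these paths, we obtain
\(G''\).

\emph{Step 4: changing the orientation.}
For \(r\ge0\), put \(\ell_r(z)=\min(\ell(z),r+\epsilon)\), where
\(\epsilon\in\{0,1\}\) is chosen so that \(r+\epsilon\equiv\ell(z)\pmod2\).
The values of \(\ell_r\) at adjacent vertices differ by \(1\). Let \(G_r\) be
the orientation in which \(\ell_r\) increases along arrows. Then \(G_0=G''\)
and \(G_{28D+2}=G'\).

The functions \(\ell_r\) and \(\ell_{r+1}\) differ exactly at those \(z\) for
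which \(\ell(z)>r\) and \(\ell(z)\equiv r\pmod2\). These vertices are sources
of \(G_r\), and the corner is not among them. Mutating at all of them turns
\(G_r\) into \(G_{r+1}\). As valences are at most \(3\), Lemma~\ref{degree}
shows that this multiplies \(H\) by at most \(4\). So we reach \(G'\), having
multiplied \(H\) by at most \(4^{28D+2}\), which is polynomial in \(s\).

\emph{Step 5: contracting the trees.}
Apply Lemma~\ref{contract} to the set consisting of \(o'\) and all vertices of
the subdivided outgoing trees other than those of \(\mathcal U\). Then apply
its reversed form to the remaining vertices outside
\(\{o\}\cup\mathcal U\cup\mathcal C\). The result is \(Q\), with \(o\) in the
place of \(0\). We have used Lemma~\ref{contract} three times in all, so \(H\)
remains polynomially bounded.
\end{proof}

\section{Edge weights for Specht modules}\label{sec:specht}

Start from a seed given by Proposition~\ref{realize}, so that \(f=x_0\).
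Mutate at \(0\) and discard it. Since \(0\) is a source of \(Q\), the quiver
on \(\mathcal U\cup\mathcal C\) is unchanged. At \(v=1\) the exchange relation
gives
\begin{equation}\label{first}
f=M_1+M_2\prod_{u\in\mathcal U}x_u,
\end{equation}
where \(M_1\) and \(M_2\) are Laurent monomials in the inactive variables. We
now prove the two main results.

\begin{thr}\label{allintegers}
There is a constant \(m_0\) such that every positive integer is an edge weight
of \(\Gamma_\lambda\) for some partition \(\lambda\) with at most \(m_0\) rows.
\end{thr}

\begin{proof}
Let \(Q\) have one arrow \(0\to u\) and two arrows \(u\to c\), and let \(m_0\)
be the integer \(m\) given by Proposition~\ref{realize}. Put \(z_0=x_u\) and
\(z_1=x_c\). Mutating alternately at \(u\) and \(c\), beginning with \(u\), we
obtain variables \(z_2,z_3,\dots\).

For the moment set \(v\) and all inactive variables equal to \(1\). Then
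\(f=1+z_0\) and \(z_{j-1}z_{j+1}=1+z_j^2\). It follows that
\(\zeta=(1+z_j^2+z_{j+1}^2)/(z_jz_{j+1})\) does not depend on \(j\), and that
\(z_{j-1}=\zeta z_j-z_{j+1}\). Fix \(r\ge1\), and expand in terms of \(z_r\)
and \(z_{r+1}\). By descending induction on \(j\le r+1\), the part of \(z_j\)
of highest degree in \(z_r\) is \(z_r^{r+1-j}z_{r+1}^{j-r}\). So the part of
\(f\) of degree \(r+1\) in \(z_r\) is one monomial with coefficient \(1\).

Now return to the quantum seed containing \(z_r\) and \(z_{r+1}\), and let
\(k\) be the vertex carrying \(z_r\). By the nonnegativity in
Theorem~\ref{bridge}(i), no cancellation occurred in the specialization. Hence
the part of \eqref{laurent} of degree \(r+1\) in \(X_k\) is a power of
\(v^{1/2}\) times \(X^{g}X_k^{r+1}\), for a single \(g\) with \(g_k=0\).

Mutate at \(k\). By \eqref{qexchange}, the part of \(f\) of degree \(-(r+1)\)
in the new variable is a power of \(v^{1/2}\) times
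\(X^g(Y_1+Y_2)^{r+1}\). By the quantum binomial theorem, one of the
coefficients \(\gamma_{g'}\) in the new seed is a power of \(v^{1/2}\) times
the Gaussian binomial coefficient
\[
\frac{(1-t^{r+1})(1-t^r)}{(1-t)(1-t^2)},\qquad t=v^e .
\]
For \(0\le j<r\), the coefficient of \(t^j\) in this polynomial is
\(\lfloor j/2\rfloor+1\). As \(r\) is arbitrary, Theorem~\ref{bridge}(i) gives
the result.
\end{proof}

Let \(G\) be a finite graph with vertex set \(\mathcal C\) and edge set
\(\mathcal U\). We allow multiple edges, but no loops or isolated vertices.
For \(A\subseteq\mathcal U\), let \(\deg_A(c)\) be the number of edges in
\(A\) incident with \(c\), and define
\[
Z(G)=\sum_{A\subseteq\mathcal U}\ \prod_{c\in\mathcal C}\deg_A(c).
\]

\begin{lem}\label{Zoracle}
The number \(Z(G)\) can be computed with an oracle in time polynomial in the
size of \(G\).
\end{lem}

\begin{proof}
Let \(Q\) be the three-layer quiver with an arrow \(u\to c\) whenever \(c\) is
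an end of the edge \(u\); we then write \(c\in u\). Start from \eqref{first},
at \(v=1\). For active \(k\) put \(y_k=\Pin_k/\Pout_k\). These Laurent
monomials are multiplicatively independent, because the columns of the
exchange matrix are linearly independent.

Suppose that we mutate at a source \(k\) of the active quiver, and use primes
for the new seed. The exchange relation and \cite[Proposition~3.9]{FZ} give
\begin{equation}\label{source}
x_k=\frac{\Pin_k}{x_k'}\,(1+y_k'),\qquad y_k=\frac1{y_k'},\qquad
y_j=y_j'(1+y_k')^{b_{kj}}\quad(j\ne k).
\end{equation}
Here \(\Pin_k\) involves only inactive variables.

We mutate at all vertices of \(\mathcal U\), then at all vertices of
\(\mathcal C\), and then at all vertices of \(\mathcal U\) again. Each is a
source when it is mutated. After each round we drop the primes, and \(M\)
denotes a Laurent monomial in the inactive variables, which may change from
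round to round. By \eqref{source}, after the first round
\[
f-M_1=M\prod_ux_u^{-1}\prod_u(1+y_u).
\]
After the second round
\[
f-M_1=M\prod_ux_u^{-1}\prod_u\Bigl(1+y_u\prod_{c\in u}(1+y_c)\Bigr).
\]
After the third round \(f-M_1=M\,\Phi\prod_ux_u\), where
\[
\Phi=\prod_u\frac1{1+y_u}
\biggl(1+y_u^{-1}\prod_{c\in u}\Bigl(1+y_c\prod_{u'\ni c}(1+y_{u'})\Bigr)\biggr).
\]
The large bracket indexed by \(u\) vanishes at \(y_u=-1\), so \(\Phi\) is a
Laurent polynomial in the \(y_k\).

Expand the product of the large brackets as a sum over subsets
\(A\subseteq\mathcal U\). Since each edge has two ends, the coefficient of
\(\prod_cy_c\) in \(\Phi\), regarded as a polynomial in the \(y_c\), is
\[
\prod_u(1+y_u)\sum_{A\subseteq\mathcal U}\ \prod_{u\in A}y_u^{-1}\prod_c\deg_A(c).
\]
The constant term of this expression in the \(y_u\) is \(Z(G)\). Let \(g\) be
the exponent of the monomial \(M\prod_ux_u\prod_cy_c\). In the final seed the
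arrows go from \(\mathcal C\) to \(\mathcal U\), so \(g_u=-1\) for all \(u\).
In particular this monomial is not \(M_1\). Therefore \(\gamma_g(1)=Z(G)\),
which is positive.

It remains to check the bounds in Theorem~\ref{bridge}(ii). Let \(s\) be the
number of arrows of \(Q\). By Lemma~\ref{degree}, the mutation at \(0\) and
each of the three rounds multiply \(H\) by at most \(1+s\). With
Proposition~\ref{realize}, this shows that all degrees are polynomially
bounded, and so are the exponents in all the monomials \(\Pin_k\) and
\(\Pout_k\) with \(k\) active. Hence the exponents in \(M_1\), in \(M\) and in
the \(y_k\) are polynomially bounded. Each \(y_k\) occurs in \(\Phi\) with
exponents between \(-1\) and \(2s\). So all exponents in the classical
expansion of \(f\) are polynomially bounded. By Theorem~\ref{bridge}(i), the
quantum expansion has the same exponents. Thus Theorem~\ref{bridge}(ii)
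applies.
\end{proof}

\begin{thr}\label{hard}
The problem of computing \(\mu(t,u)\), for a given relevant pair of standard
tableaux of the same shape, is \(\#\mathrm P\)-hard under polynomial-time
Turing reductions.
\end{thr}

\begin{proof}
The number \(Z(G)\) counts pairs \((\phi,A)\), where \(\phi\) assigns to each
vertex an incident edge and \(A\) contains the image of \(\phi\). If \(\delta\)
edges are assigned to both of their ends, there are
\(2^{|\mathcal U|-|\mathcal C|+\delta}\) choices of \(A\). Now \(2^\delta\) is
the number of subsets of these \(\delta\) edges, and each such subset is a
matching. Summing first over matchings \(\mathcal M\), we obtain
\begin{equation}\label{matchings}
Z(G)=2^{|\mathcal U|-|\mathcal C|}\sum_{\mathcal M}\
\prod_{c\text{ not covered by }\mathcal M}\deg(c).
\end{equation}

Let \(G_0\) be a simple graph with \(p\) vertices and \(e\) edges, and let
\(m_k\) be the number of its matchings with \(k\) edges. For an integer
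\(r\ge p\), form \(G_r\) by doubling every edge of \(G_0\) and attaching
\(t_c=r-\deg_{G_0}(c)\) pendant edges to each vertex \(c\). A matching of
\(G_r\) consists of a matching of the doubled graph together with some pendant
edges. A vertex \(c\) of \(G_0\) that is not covered by the former is either
left uncovered, or covered by one of its \(t_c\) pendant edges. It therefore
contributes the factor \(\deg_{G_r}(c)+t_c=2r\) to \eqref{matchings}. The new
vertices have degree \(1\). Hence
\[
Z(G_r)=2^{2e-p}\sum_k2^km_k\,(2r)^{p-2k}.
\]
By Lemma~\ref{Zoracle}, an oracle allows us to compute \(Z(G_r)\) for
\(r=p,\dots,2p\) in polynomial time. Interpolation then gives all the \(m_k\),
and in particular the number of perfect matchings of \(G_0\). Counting perfect
matchings is \(\#\mathrm P\)-hard, by Valiant's theorem \cite{Val}.
\end{proof}

The Robinson--Schensted correspondence can be inverted in polynomial time, so
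we obtain the following consequence.

\begin{cor}
Given permutations \(x,y\in W_n\), it is \(\#\mathrm P\)-hard to compute
\(\mu(x,y)\), and hence to compute \(P_{x,y}\). This remains true when \(x\)
and \(y\) are required to lie in the same left cell.
\end{cor}

\begin{rem}
The constant \(m_0\) produced by our proof is large, and we have not tried to
minimize it. By \cite{LS} it must be at least \(3\); we do not know whether
three rows suffice. In Theorem~\ref{hard} the number of rows is not bounded.
\end{rem}

\end{document}
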